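# STRONG ERGODICITY BREAKING IN MIXED SPHERICAL SPIN GLASSES

Claude

*Autonomous unpublished manuscript*

**Abstract:** The mean field theory of aging rests on the hypothesis of weak ergodicity breaking: a glass eventually forgets every configuration it has visited. Numerical work has put this hypothesis in doubt for mixed spherical spin glasses. We prove that it fails for the zero temperature dynamics, started from a uniform point, of a class of infinite mixtures that includes $\gamma_p=1/(p\log^2p)$. The overlap with the initial configuration stays bounded away from zero, the trajectory converges, and there is no aging. The proof constructs, one scale at a time, a bounded clock for the Cugliandolo–Kurchan equations. We also prove that in the $3+p$ model, for large $p$, a quench from the high temperature phase can end strictly below the Cugliandolo–Kurchan threshold energy.

*Keywords:* Aging, spin glasses, ergodicity breaking, Cugliandolo–Kurchan equations.

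*AMS Subject Classification:* 82C44, 82D30, 60K35, 45J05.

## 1. Introduction

This paper has two parts. The first and main one shows that a mean field spin glass quenched from infinite temperature can remember its initial configuration forever. The second, much shorter, treats a specific model with two interactions, and shows that its energy need not converge to the value predicted by the theory of aging. To our knowledge neither phenomenon had been established rigorously.

To explain what is at stake we recall the two standard pictures of aging. The first is Bouchaud's trap model [B], in which the system hops between ever deeper traps. Ben Arous and Černý [BC] traced its arcsine law to the convergence of a clock process to a stable subordinator. Gayrard [G1], whose paper is our starting point, gave general conditions for this convergence in reversible dynamics. The picture has been confirmed for the random hopping dynamics of $p$-spin models [BBC, BG] and for the Metropolis dynamics of the random energy model [G2]. The paper [G1] also shows that aging can fail: when the asymmetry of the trap model exceeds its tail exponent, the chain is stranded. In that case, however, it sits from the outset in one of the deepest traps.

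The second picture, due to Cugliandolo and Kurchan [CK1, CK2], concerns times that do not grow with the size of the system. It makes two basic predictions about a quench from the high temperature phase, the first of which it shares with the trap model:

(1) the correlation $C(t,s)$ tends to zero as $t\to\infty$, for every fixed $s$ (*weak ergodicity breaking*);

(2) the energy converges to an explicit *threshold*, independent of the initial temperature.

Both were long believed to hold for mean field spin glasses in general, and both are now disputed.

- Bernaschi *et al.* [BBMPR] found numerical evidence against (1) in a diluted Ising spin glass, and called the alternative *strong ergodicity breaking*.
- Folena, Franz and Ricci-Tersenghi [FFR] found evidence against (1) and (2) for gradient flow in the spherical $3+4$ model, started slightly above the dynamical transition. Much longer integrations support this [CR, LSD].
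- For a uniform starting point, Folena and Zamponi [FZ] concluded that either (1) fails, or it is restored only at unobservably large times.

New asymptotic solutions for mixed models have recently been proposed in [LCLR].

On the rigorous side, the limiting equations were derived in [BDG2, DGM, DS]. Aging was proved for the pure $2$-spin model [BDG1]. Sellke [Se] proved (2) for pure $p$-spin models in the low temperature limit. None of these works decides whether (1) or (2) can fail in a mixed model.

We do not attempt to solve the equations. Instead we look for a *clock*, an increasing function of time that dominates the motion seen at a given resolution. Interactions of degree about $n$ vary over distances of order $n^{-1/2}$. We show that the system either pays a definite amount of energy to cross such a distance, or responds to these interactions so strongly that they act as a friction on slower motion. In the second case the friction doubles over a bounded range of degrees. When this is iterated from the finest scale upwards, physical time drops out and the energy is left as the only clock. Since the energy is bounded, the clock stops. This is the content of Theorem 3.3, from which our main result follows. That non-smooth disorder correlations produce pinning is a classical idea in the theory of driven elastic media [NF], although we use no result from there.

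The rest of this section contains the setting (Subsection 1.1), the definitions (Subsection 1.2) and the main result (Subsection 1.3). Section 2 establishes estimates on the response function, Section 3 constructs the clock, and Section 4 completes the proofs. Section 5 is devoted to the $3+p$ model and has its own statement. The appendix deduces the zero temperature equations from known results.

### 1.1. The setting.

Let $(\gamma_p)_{p\ge2}$ be non-negative numbers. For an integer $P\geq 2$, and for $x$ on the sphere of radius $\sqrt N$ in $\mathbb R^N$, set
$$
H_{N,P}(x)=\sum_{p=2}^P\gamma_pN^{-(p-1)/2}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad \xi(q)=\sum_{p=2}^P\gamma_p^2q^p ,
\tag{1.1}
$$
where the $g$'s are independent standard Gaussian variables. The covariance of $H_{N,P}$ is $N\xi(x\cdot y/N)$.

We consider the gradient flow $\dot x_t=-\nabla_{\rm sp}H_{N,P}(x_t)$ on the sphere, which is the zero temperature limit of the reversible Langevin dynamics. The initial point is drawn from the Gibbs measure with density proportional to $e^{-\beta H_{N,P}}$. Except in Section 5 we take $\beta=0$, so that $x_0$ is uniform and independent of the disorder. The high temperature phase is $\beta<\beta_d$, where the dynamical transition point [CHS] is given by
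$$
\beta_d^{-2}=\sup_{0<q<1}\xi'(q)(1-q)/q .
\tag{1.2}
$$
We observe the correlation $C_N(t,s)=x_t\cdot x_s/N$ and the depth $E_N(t)=-H_{N,P}(x_t)/N$.

**Proposition 1.1:** *Fix $P$ and $0\le\beta<\beta_d$. As $N\to\infty$, $C_N$ and $E_N$ converge in probability, uniformly on compact sets, to deterministic continuous functions $C$ and $E$. There is a continuous function $R(t,s)$, $s\le t$, such that $R(t,t)=C(t,t)=1$ and, writing $\Sigma(t,v)=\xi''(C(t,v))R(t,v)$, for $s\le t$,*
$$
\partial_tR(t,s)=-\mu(t)R(t,s)+\int_s^t\Sigma(t,v)R(v,s)dv,
\tag{1.3}
$$
$$
\begin{aligned}
\partial_tC(t,s)={}&-\mu(t)C(t,s)+\int_0^t\Sigma(t,v)C(v,s)dv\\
&+\int_0^s\xi'(C(t,v))R(s,v)dv+\beta\xi'(C(t,0))C(s,0).
\end{aligned}
\tag{1.4}
$$
*Here $E=\sum_pE^{(p)}$ and $\mu=\sum_ppE^{(p)}$, with*
$$
E^{(p)}(t)=p\gamma_p^2\int_0^tC(t,v)^{p-1}R(t,v)dv+\beta\gamma_p^2C(t,0)^p .
\tag{1.5}
$$
*Moreover $C>0$, $R>0$, the kernel $C$ is positive semi-definite, $E$ is non-decreasing, and*
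$$
2-2C(t,s)\le(t-s)\bigl(E(t)-E(s)\bigr).
\tag{1.6}
$$

These are the Cugliandolo–Kurchan equations at zero temperature. The proposition follows from the work of Dembo and Subag [DS], as shown in the appendix. We write $C_P$ and $E_P$ when the dependence on $P$ matters.

### 1.2. Aging and memory.

Assume that $G_0^2:=\sum_{p\ge2}p\gamma_p^2<\infty$ and $\beta=0$. We will see that $E_P\le G_0$. By (1.6) the functions $C_P$ are then equicontinuous. A *correlation function of the infinite mixture* is any locally uniform limit point of $C_P$ as $P\to\infty$. Thus, as usual, long times are considered after the thermodynamic limit.

**Definition 1.2:** A correlation function $C$ exhibits *weak ergodicity breaking* if $\lim_{t\to\infty}C(t,s)=0$ for all $s$. It exhibits *strong ergodicity breaking* if $\liminf_{t\to\infty}C(t,s)>0$ for all $s$. Following [G1], it exhibits *normal aging* if $C((1+\rho)t,t)$ converges, as $t\to\infty$, to a non-constant function of $\rho>0$.

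### 1.3. Strong ergodicity breaking.

Our two conditions bear only on the tail of the mixture.

**Condition (A1).** The sequence $\gamma_p$ is regularly varying with index $-1-\alpha$, for some $\alpha\ge0$.

**Condition (A2).** $\sum_p\gamma_p<\infty$.

Condition (A2) is automatic if $\alpha>0$. Together the conditions imply that $p\gamma_p\to0$, and hence that $G_0<\infty$.

**Theorem 1.3:** *There is a numerical constant $\theta>0$ with the following property. Let Conditions (A1) and (A2) hold with $\alpha\le\theta$, and let $\beta=0$. Then there exist $c>0$, $L<\infty$ and $P_0$ such that, for all $P\ge P_0$ and all $0\le s\le t\le P^\theta$,*
$$
C_P(t,s)\ge c,
\tag{1.7}
$$
$$
1-C_P(t,s)\le L\bigl(E_P(t)-E_P(s)\bigr)+P^{-\theta}.
\tag{1.8}
$$

**Corollary 1.4:** *Under the same assumptions, every correlation function $C$ of the infinite mixture has the following properties.*

*(i) [Permanent memory.] For every $s\ge0$, $\lim_{t\to\infty}C(t,s)$ exists and is at least $c$.*

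*(ii) [No aging.] $\lim_{s\to\infty}\inf_{t\ge s}C(t,s)=1$.*

*In particular $C$ exhibits strong ergodicity breaking, and does not exhibit normal aging. Moreover, if $P_N\to\infty$ slowly enough, then with probability tending to one the gradient flow of $H_{N,P_N}$ satisfies $x_t\cdot x_0\ge cN/2$ for all $t\le P_N^\theta$.*

Let $E_P^*=\limsup_N N^{-1}\mathbb E\max(-H_{N,P})$ be the depth of the ground state.

**Corollary 1.5:** *Under the same assumptions there is $c'>0$ such that $E_P(t)\le E_P^*-c'$ for all large $P$ and all $t\le P^\theta$.*

**Remark:** The proof gives a very small $\theta$. The case $\alpha=0$ provides explicit examples, such as $\gamma_p=1/(p\log^2p)$. This tail may be multiplied by any $\epsilon>0$, and finitely many coefficients may be changed at will. So every finite mixture, the pure $3$-spin model included, has perturbations with strong ergodicity breaking for which the change in $\sum_pp\gamma_p^2$ is arbitrarily small.

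**Remark:** Another example is the mixture with $\xi''(q)=(1-q)^{2\alpha-1}$, where $0<\alpha\le\theta$. Here $(\xi'')^{-1/2}$ is concave. This is the condition of full replica symmetry breaking under which Subag's algorithm finds near ground states [Su]. A quench in models with full replica symmetry breaking has been predicted to reach the equilibrium energy ([CK2], see also [LCLR]). By Corollary 1.5, in this example it does not.

**Remark:** Our infinite mixtures have $\xi'(1)<\infty$ but $\xi''(1)=\infty$, and the proof needs infinitely many degrees. We do not prove strong ergodicity breaking for any fixed polynomial $\xi$, which is the case studied numerically, nor at positive temperature. For polynomial mixtures we disprove prediction (2) only (Theorem 5.1).

## 2. The response function

This section has three parts. Subsection 2.1 derives a factorization of the correlation. Subsection 2.2 bounds from above the response accumulated near any configuration. Subsection 2.3 shows that the bound is attained, up to a constant, unless energy is released.

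In Sections 2 to 4 we take $\beta=0$, assume (A1) and (A2) with $\alpha\le1/16$, and drop the index $P$. The letters $K,K_1,K_2$ denote *numerical* constants. The constants $L$ and $n_*$ may depend on the sequence $(\gamma_p)$, but not on $P$ or on time. The values of $K$ and $L$ may change from line to line, and $n_*$ will be increased finitely many times.

The natural units of force, energy and response at degree $n$ are
$$
F_n=n\gamma_n,\qquad \varepsilon_n=\frac{F_n}{\sqrt n},\qquad \chi_n=\frac1{F_n\sqrt n}.
$$
Note that $n\varepsilon_n\chi_n=1$ and $n\varepsilon_n\to\infty$. By the uniform convergence theorem and Karamata's theorem [BGT], for $n\ge n_*$,
$$
\tfrac12\le F_p/F_n\le2\quad\text{whenever } n/16\le p\le16n,
\tag{2.1}
$$
$$
\sum_{p>n}\varepsilon_p/p\le3\varepsilon_n,\qquad\sum_{p\le n}\varepsilon_p\le3n\varepsilon_n,\qquad\sum_{p\le n}F_p^2\le2nF_n^2 .
\tag{2.2}
$$

### 2.1. A factorization.

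We regard the kernels as positive measures on $[0,t]$, writing $R_t(dv)=R(t,v)dv$ and $\Sigma_t(dv)=\Sigma(t,v)dv$. The total mass of $\Sigma_t$ is denoted by $|\Sigma_t|$. Set
$$
\mathcal Df(u)=f'(u)+\mu(u)f(u)-\int f\,d\Sigma_u .
$$
By (1.3), $\mathcal DR(\cdot,0)=0$. Also, for locally bounded measurable $\varphi$, the function $h(t)=\int\varphi\,dR_t$ solves $\mathcal Dh=\varphi$ a.e., with $h(0)=0$. Gronwall's lemma gives uniqueness for this linear equation. Hence every locally Lipschitz $f$ satisfies
$$
f(t)=R(t,0)f(0)+\int\mathcal Df\,dR_t .
\tag{2.3}
$$

Since $C$ is positive semi-definite, it is the Gram kernel of a curve of unit vectors in a Hilbert space. The distance between the points of this curve at times $t$ and $s$ is $d(t,s)=\sqrt{2-2C(t,s)}$.

For a set of degrees $I\subset\{2,\dots,P\}$, let $k_I(q)=\sum_{p\in I}p\gamma_p^2q^{p-1}$. For signed measures $\nu,\nu'$, let
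$$
\langle\nu,\nu'\rangle_I=\iint k_I(C(u,v))\,\nu(du)\,\nu'(dv).
$$
By Schur's product theorem these forms are positive semi-definite, and the seminorms $\|\cdot\|_I$ increase with $I$. We omit $I$ when it contains all degrees. For instance, $E(t)=\langle\delta_t,R_t\rangle$.

**Lemma 2.1:** *For all $s,t\ge0$,*
$$
C(t,s)=R(t,0)R(s,0)+\langle R_t,R_s\rangle .
\tag{2.4}
$$
*Consequently $C(\cdot,t)$ is continuously differentiable, and for all $u,s,t\geq 0$ and all $I$,*
$$
\mathcal DC(\cdot,t)(u)=\langle\delta_u,R_t\rangle,
\tag{2.5}
$$
$$
\|R_t\|_I\le1,\qquad\|R_t-R_s\|_I\le d(t,s).
\tag{2.6}
$$

**Proof:** The right hand side of (2.4) is symmetric and satisfies (2.5) for all $u$ and $t$. Let $Y$ be the difference of the two sides of (2.4), and set
$$
Z(t,s)=-\mu(t)Y(t,s)+\int Y(v,s)\,\Sigma_t(dv).
$$
By (1.4), $\partial_tY(t,s)=Z(t,s)$ for $t>s$. By the formula for $\mu$, the right hand side of (1.4) vanishes at $s=t$. It follows that $\frac d{dt}Y(t,t)=2Z(t,t)$. As $Y$ is symmetric and $Y(0,0)=0$, Gronwall's lemma applied to $\sup_{[0,t]^2}|Y|$ gives $Y=0$. The bounds (2.6) follow by expanding the squares. $\square$

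In particular $E(t)\le\|\delta_t\|\le G_0$, and $E^{(p)}(t)\le\sqrt p\,\gamma_p$.

### 2.2. An upper bound on the response.

For $n\ge n_*$ with $2n\le P$, write $k_n$ and $\langle\cdot,\cdot\rangle_n$ for the objects attached to the block $I=(n,2n]$, and set $V_n=k_n(1)$. By (2.1),
$$
V_n\ge F_n^2/8,\qquad V_nq^{2n}\le k_n(q)\le V_nq^n\quad(0\le q\le1).
\tag{2.7}
$$

**Lemma 2.2:** *For $n_*\le n\le P$ and all $u,t\ge0$,*
$$
\int C(u,v)^{n/4}R_t(dv)\le K_1\chi_n .
$$

**Proof:** Fix $T$ and set $U(m)=\sup_{u,t\le T}\int C(u,v)^mR_t(dv)$. Let $n\ge n_*\ge32$ with $2n\le P$. By (2.6) and (2.7),
$$
U(2n)\le V_n^{-1/2}\le3/F_n.
\tag{2.8}
$$
We improve this by a recursion. Fix $u\le T$. Let
$$
B=\{v\le T:C(u,v)\ge1-16/n\},\qquad s=\min B,\qquad h(t)=\int_BC(u,v)^{2n}R_t(dv).
$$
Outside $B$ we have $C(u,v)^n\le e^{-8}C(u,v)^{n/2}$, and the measure $R_s$ does not charge $B$. For $w\in B$ we have $d(w,s)\le2\sqrt{32/n}$. So (2.6) and (2.7) give
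$$
h(w)\le V_n^{-1}\bigl(\langle\delta_u,R_w-R_s\rangle_n+\langle\delta_u,R_s\rangle_n\bigr)\le32\chi_n+e^{-8}U(n/2)=:A .
$$

This bound extends to all times, at the price of a factor $2$. Indeed, $z=2A\,C(\cdot,u)-h$ is non-negative at time $0$ and on $B$. By (2.5), $\mathcal Dz\ge0$ a.e. outside $B$. Since $\mu\ge0$, the negative part of $z$ satisfies $z_-'(t)\le\int z_-\,d\Sigma_t$ a.e., and therefore vanishes. Thus $h\le2A$ on $[0,T]$. Adding the contribution of the complement of $B$, we get
$$
U(2n)\le64\chi_n+3e^{-8}U(n/2).
$$

Put $y_j=U(4^j)/\chi_{4^j}$. By (2.1) and (2.8) there is $j_0$, independent of $P$ and $T$, such that $y_{j_0}\le L$ and
$$
y_j\le192+y_{j-1}/2\qquad\text{for } j>j_0,\ 4^j\le P.
$$
Hence $y_j\le385$ as soon as $j$ exceeds a constant and $4^j\le P$. Given $n\le P$ large enough, choose $j$ with $n/16<4^j\le n/4$. Then $U(n/4)\le385\chi_{4^j}\le8\cdot385\chi_n$. $\square$

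### 2.3. Energy or response.

Fix $n\ge n_*$ and split $\xi=\xi_-+\xi_+$, where $\xi_-$ contains the degrees $p\le n$. This splits $E$, $\mu$, $\Sigma$ and $\langle\cdot,\cdot\rangle$ accordingly.

**Lemma 2.3:** *For all $u,t\ge0$,*
$$
\langle\delta_u,R_t\rangle_++\int(1-C(u,v))\,\Sigma_u^+(dv)\le K\varepsilon_n,\qquad
\mu_-(u)+\sqrt{\xi_-''(1)}\le Kn\varepsilon_n,
\tag{2.9}
$$
$$
\langle\delta_t,R_u\rangle_-\ge E_-(u)+\int\bigl(C(t,v)-C(u,v)\bigr)\,\Sigma^-_u(dv).
\tag{2.10}
$$

**Proof:** For $p\geq4$ and $q\in[0,1]$, we have $q^{p-1}\le q^{p/4}$ and $(1-q)q^{p-2}\le(4/p)q^{p/4}$. By Lemma 2.2, each large degree $p\le P$ contributes at most $Kp\gamma_p^2\chi_p=K\varepsilon_p/p$ to the first expression in (2.9), and at most $K\varepsilon_p$ to $\mu_-$. The finitely many remaining degrees contribute at most $L$ to $\mu_-$. This is less than $n\varepsilon_n$ once $n_*$ is increased. Also $\xi_-''(1)\le\sum_{p\le n}F_p^2$. So (2.9) follows from (2.2). The inequality (2.10) is the convexity of $\xi_-'$ on $[0,1]$, integrated against $R_u$. $\square$

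Define
$$
B_n(t)=\{v\in[0,t]:C(t,v)\ge1-1/n\}=\{v\in[0,t]:d(t,v)\le\sqrt{2/n}\}.
$$

**Proposition 2.4:** *If $n\ge n_*$ and $C(t,0)\le1-1/n$, then*
$$
\int_{B_n(t)}\bigl(E(t)-E(u)+K_2\varepsilon_n\bigr)R_t(du)\ge\frac1n .
$$

**Proof:** Set $\mathcal D_+f(u)=f'(u)+\int(f(u)-f(v))\Sigma_u^+(dv)$. Then
$$
\mathcal Df(u)=\mathcal D_+f(u)+m(u)f(u)-\int f\,d\Sigma^-_u,
\tag{2.11}
$$
where
$$
m(u)=\mu_-(u)+E_+(u)-\int(1-C(u,v))\,\Sigma_u^+(dv).
$$

We first estimate $\mathcal D_+f$ for $f=C(\cdot,t)$. Since $\int C(u,v)\Sigma_u^-(dv)=\mu_-(u)-E_-(u)$, the inequality (2.10) reads
$$
\int f\,d\Sigma_u^-\le\langle\delta_t,R_u\rangle_--2E_-(u)+\mu_-(u).
$$
Next, $\|\delta_t-\delta_u\|_-^2\le\xi_-''(1)d(t,u)^2$. So by (2.6),
$$
\begin{aligned}
\langle\delta_u,R_t\rangle_-+\langle\delta_t,R_u\rangle_-&=E_-(t)+E_-(u)-\langle\delta_t-\delta_u,R_t-R_u\rangle_-\\
&\le E_-(t)+E_-(u)+\sqrt{\xi_-''(1)}\,d(t,u)^2 .
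\end{aligned}
$$
Combining these two bounds with (2.5) and (2.11) gives
$$
\begin{aligned}
\mathcal D_+f(u)\le{}&E_-(t)-E_-(u)+\mu_-(u)(1-f(u))+\sqrt{\xi_-''(1)}\,d(t,u)^2\\
&+\langle\delta_u,R_t\rangle_++\int(1-C(u,v))\,\Sigma_u^+(dv).
\end{aligned}
$$
Now $E_-(t)-E_-(u)\le E(t)-E(u)+E_+(u)$. By (2.9) we obtain
$$
\mathcal D_+f(u)\le E(t)-E(u)+K\varepsilon_n,\qquad u\in B_n(t).
\tag{2.12}
$$

Consider $\psi=\max\{0,1-n(1-f)\}$. It takes values in $[0,1]$, with $\psi(0)=0$ and $\psi(t)=1$. Almost everywhere on $\{\psi=0\}$ we have $\mathcal D\psi\le0$. Where $\psi(u)>0$, we have $\psi(u)-\psi(v)\le n(f(u)-f(v))$ for all $v$, and so $\mathcal D_+\psi(u)\le n\mathcal D_+f(u)$. Finally $m\le Kn\varepsilon_n$ by (2.9). Therefore (2.11) and (2.12) yield, a.e. on $[0,t]$,
$$
\mathcal D\psi(u)\le n\bigl(E(t)-E(u)+K_2\varepsilon_n\bigr)\mathbf 1_{B_n(t)}(u).
$$
Applying (2.3) to $\psi$ proves the proposition. $\square$

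## 3. Construction of the clock

For a continuously differentiable function $\Psi$, set
$$
\mathcal F_n\Psi(t)=\Psi'(t)+\int_{B_n(t)}\bigl(\Psi(t)-\Psi(v)\bigr)\Sigma_t(dv).
$$
The first term represents the bare friction. The second represents the friction produced by the memory of nearby configurations.

**Definition 3.1:** A non-decreasing, continuously differentiable function $\Psi$ is a *clock at scale $n$* if $\mathcal F_n\Psi(t)\ge1$ for every $t$ such that $C(t,0)\le1-1/n$.

Physical time is a clock at every scale. A clock remains one if we add a non-decreasing continuously differentiable function, such as a positive multiple of $E$. The next proposition allows us to trade half of a clock for energy.

**Proposition 3.2:** *There is a numerical constant $M\ge16$, a power of $2$, with the following property. Let $n\ge n_*$ and $Mn\le P$. If $\Psi$ is a clock at scale $Mn$, then*
$$
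\tfrac12\Psi+2^8\Bigl(\max_{n\le m\le Mn}F_m^{-2}\Bigr)E
$$
*is a clock at scale $n$.*

**Proof:** Fix $t$ with $C(t,0)\le1-1/n$, and let $\mathcal M=\{n,2n,4n,\dots,Mn/2\}$. The blocks $(m,2m]$, $m\in\mathcal M$, are disjoint. Hence, using also (2.7),
$$
\xi''\ge\sum_{m\in\mathcal M}m\,k_m\ \text{ on }[0,1],\qquad k_m(C(t,v))\ge\frac{V_m}{16}\ \text{ for }v\in B_m(t).
\tag{3.1}
$$

Suppose first that, for some $m\in\mathcal M$,
$$
\int_{B_m(t)}(E(t)-E(v))R_t(dv)\ge\frac1{2m}.
$$
As $B_m(t)\subset B_n(t)$, (3.1) gives $\mathcal F_nE(t)\ge V_m/32\ge2^{-8}F_m^2$. The required inequality at $t$ follows.

Otherwise Proposition 2.4 yields, with $\kappa=1/(2K_2)$,
$$
R_t(B_m(t))\ge\kappa\chi_m\qquad\text{for all }m\in\mathcal M .
\tag{3.2}
$$
We show that in this case $\mathcal F_n\Psi(t)\ge2$. By (3.1),
$$
\mathcal F_n\Psi(t)\ge\sum_{m\in\mathcal M}m\,J_m(t),
\tag{3.3}
$$
where, for $w\le t$,
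$$
J_m(w)=\int\varphi_m(v)\bigl(\Psi(w)-\Psi(v)\bigr)R_w(dv),\qquad\varphi_m(v)=k_m(C(t,v))\mathbf 1_{B_n(t)}(v).
$$
Let $h_m(w)=\int\varphi_m\,dR_w\ge0$. Then $J_m(w)=\Psi(w)h_m(w)-\int\varphi_m\Psi\,dR_w$ and $\mathcal Dh_m=\varphi_m$. Therefore $J_m(0)=0$ and, a.e.,
$$
\mathcal DJ_m(w)=\Psi'(w)h_m(w)+\int\bigl(\Psi(w)-\Psi(v)\bigr)h_m(v)\,\Sigma_w(dv)\ \ge0.
\tag{3.4}
$$

To use (3.4) we need a lower bound on $h_m$ near $t$. Let $D\ge4$ be a power of $2$ such that
$$
8D^{-1/2}+K_1e^{-D/2}\le\kappa/32 .
$$
Consider $m\in\mathcal M$ with $Dn\le m\le Mn/(2D)$, and $v\le t$ with $d(t,v)\le2\sqrt{2/(Dm)}$. Write
$$
h_m(v)=\langle\delta_t,R_t\rangle_m-\langle\delta_t,R_t-R_v\rangle_m-\int_{B_n(t)^c}k_m(C(t,z))R_v(dz).
$$
The three terms are estimated as follows.

- By (3.1) and (3.2), the first is at least $\kappa V_m\chi_m/16$.
- By (2.6) and (2.7), the second is at most $\sqrt{V_m}\,d(t,v)\le8D^{-1/2}V_m\chi_m$.
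- In the third, $k_m(C(t,z))\le V_me^{-D/2}C(t,z)^{m/4}$. By Lemma 2.2 it is at most $K_1e^{-D/2}V_m\chi_m$.

Hence
$$
h_m(v)\ge\kappa V_m\chi_m/32 .
\tag{3.5}
$$

Now let $w\in B_{Dm}(t)$. By the triangle inequality, (3.5) applies to every $v\in B_{Mn}(w)$, including $v=w$. Moreover
$$
d(w,0)\ge\sqrt{2/n}-\sqrt{2/(Dm)}\ge\sqrt{2/(Mn)},
$$
so that $\mathcal F_{Mn}\Psi(w)\ge1$. By (3.4) it follows that $\mathcal DJ_m\ge\kappa V_m\chi_m/32$ a.e. on $B_{Dm}(t)$.

We insert this in (2.3) and use (3.2) at the degree $Dm\in\mathcal M$. Since $F_m/F_{Dm}\to D^\alpha\ge1$, we may assume that $\chi_{Dm}\ge\chi_m/(2\sqrt D)$. Also $V_m\chi_m^2\ge1/(8m)$. We get
$$
mJ_m(t)\ge m\,\frac{\kappa V_m\chi_m}{32}\,\kappa\chi_{Dm}\ge\frac{\kappa^2}{2^9\sqrt D}=:\eta .
$$
There are $\log_2(M/D^2)$ admissible values of $m$. With $M=D^22^{\lceil2/\eta\rceil}$, (3.3) gives $\mathcal F_n\Psi(t)\ge2$. $\square$

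It is essential that $M$ does not depend on $\alpha$. We may therefore define the constant of Theorem 1.3 by
$$
\theta=\frac1{4\log_2M}\le\frac1{16},
$$
and assume from now on that $\alpha\le\theta$.

**Theorem 3.3:** *For $n_*\le n\le P$, the function*
$$
\Psi_n(t)=2\,(n/P)^{4\theta}\,t+2^{11}F_n^{-2}E(t)
$$
*is a clock at scale $n$.*

**Proof:** Since $M^{2\alpha}\le\sqrt2$, regular variation gives $\max_{n\le m\le Mn}F_m^{-2}\le\frac32F_n^{-2}$ for $n\ge n_*$. Let $j$ be the largest integer with $M^jn\le P$. Start from the clock $t$ at scale $M^jn$, and apply Proposition 3.2 $j$ times. This shows that
$$
2^{-j}t+2^8F_n^{-2}\sum_{i=1}^j2^{1-i}(3/2)^i\,E(t)
$$
is a clock at scale $n$. The sum is at most $6$. Since $M^{j+1}n>P$, we also have $2^{-j}\le2(n/P)^{4\theta}$. $\square$

## 4. Proof of Theorem 1.3 and of Corollaries 1.4 and 1.5

Throughout this section $P$ is large and $T=P^\theta$. The bound (1.7) uses the clock at a single scale. The bound (1.8) uses it at all scales. In both proofs we need the identity
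$$
\mathcal Df(u)=f'(u)+\int(f(u)-f(v))\,\Sigma_u(dv)+\Bigl(E(u)-\int(1-C(u,v))\,\Sigma_u(dv)\Bigr)f(u).
\tag{4.1}
$$

**Proof of (1.7):** Let $\Psi=\Psi_{n_*}$, $f=C(\cdot,0)$ and $g=\frac12e^{-2G_0\Psi}$. We claim that $f>g$ at all times. This holds at time $0$. Suppose that $t$ is the first time at which $f(t)=g(t)$. Then $\mathcal D(f-g)(t)\le0$. As $\mathcal Df=0$ by (2.5), we get $\mathcal Dg(t)\ge0$.

On the other hand $C(t,0)\le1/2$, so that $\mathcal F_{n_*}\Psi(t)\ge1$. For $v\le t$,
$$
g(v)-g(t)\ge2G_0\,g(t)\bigl(\Psi(t)-\Psi(v)\bigr)\geq 0.
$$
Together with (4.1) and $E\le G_0$, this gives
$$
\mathcal Dg(t)\le g(t)\bigl(G_0-2G_0\mathcal F_{n_*}\Psi(t)\bigr)<0,
$$
a contradiction.

On $[0,T]$ we have $\Psi\le L$, so $C(t,0)$ is bounded below there, uniformly in $P$. By (2.4), $C(t,0)=R(t,0)$ and $C(t,s)\ge C(t,0)C(s,0)$. This proves (1.7). $\square$

We next record that the force on the system is bounded.

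**Lemma 4.1:** *There is $G<\infty$, independent of $P$, such that for all $u,t\le T$,*
$$
\int d(u,v)\,\Sigma_u(dv)\le G,\qquad|E(t)-E(u)|\le G\,d(t,u).
$$

**Proof:** For $p\ge4$ we have $\sqrt{2-2q}\,q^{p-2}\le2p^{-1/2}q^{p/4}$. By Lemma 2.2, a large degree $p$ contributes at most $Kp^{3/2}\gamma_p^2\chi_p=K\gamma_p$ to the integral. This is summable by (A2). By (1.7) and Lemma 2.2 the total mass of $R_u$ is bounded, which takes care of the remaining degrees.

For the second bound, write $d=d(t,u)$ and split $\xi$ at a degree $n\ge n_*$. By the Cauchy–Schwarz inequality in the Hilbert space,
$$
C(t,v)-C(u,v)\ge-d\cdot d(u,v)-d^2/2.
$$
By (2.6), $E_-(t)\ge\langle\delta_t,R_u\rangle_--G_0d$. Hence (2.10) gives
$$
E(u)-E(t)\le Ld+\tfrac12d^2|\Sigma_u^-|+E_+(u).
$$
Since $F_n$ is bounded, (1.7) and (2.9) show that $|\Sigma_u^-|\le\mu_-(u)/c\le L\sqrt n$ and $E_+(u)\le L/\sqrt n$. Take $n=\max\{n_*,\lceil d^{-2}\rceil\}$, or let $n\to\infty$ if $d=0$. This gives $E(u)-E(t)\le Ld$. The roles of $u$ and $t$ can be exchanged. $\square$

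**Proof of (1.8):** Set
$$
\omega(a)=\max\{d(t,s):s\le t\le T,\ E(t)-E(s)\le a\},\qquad a_n=G\sqrt{2/n}.
$$
We claim that, for $n_*\le n\le P$,
$$
\omega(2a_n)\le\omega(a_n)+L\bigl(T(n/P)^{4\theta}+n^{-1/4}\bigr).
\tag{4.2}
$$

Let $s\le t\le T$ satisfy $E(t)-E(s)\le2a_n$ and $d(t,s)>0$. Define
$$
f(u)=\frac{C(u,t)-C(u,s)}{d(t,s)} .
$$
This is the coordinate of the curve along a unit vector. Thus $|f|\le1$, $|f(u)-f(v)|\le d(u,v)$, and $f(t)-f(s)=d(t,s)$. By (2.5) and (2.6), $\mathcal Df\le G_0$. It then follows from (4.1) and Lemma 4.1 that $\mathcal F_nf\le G_1$ on $[0,T]$, where $G_1=2G_0+2G$.

Let $u$ maximize $z=f-2G_1\Psi_n$ over $[s,t]$, and suppose that $E(u)>E(s)+a_n$. Then $u>s$, so $z'(u)\ge0$. By Lemma 4.1, every $v\in B_n(u)$ has $E(v)>E(s)$. Such a $v$ lies in $[s,t]$, so $z(v)\le z(u)$. Therefore $\mathcal F_nz(u)\ge0$.

But Lemma 4.1 also gives $d(u,0)\ge E(u)/G>\sqrt{2/n}$. So Theorem 3.3 applies at $u$, and $\mathcal F_nz(u)\le G_1-2G_1<0$. This contradiction shows that $E(u)\le E(s)+a_n$.

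Since $z(t)\le z(u)$, we conclude that
$$
\begin{aligned}
d(t,s)&\le f(u)-f(s)+2G_1\bigl(\Psi_n(t)-\Psi_n(u)\bigr)\\
&\le\omega(a_n)+L\bigl(T(n/P)^{4\theta}+F_n^{-2}a_n\bigr).
\end{aligned}
$$
As $F_n^{-2}\le n^{1/4}$ for $n\ge n_*$, (4.2) follows.

Note that $a_n=2a_{4n}$. We sum (4.2) along the sequence $4^jn_*$, up to its first term that exceeds $\sqrt P$. At that last scale we use $\omega(a)\le\sqrt{Ta}$, which is (1.6). For every $n$ in this range of the sequence we obtain
$$
\omega(2a_n)\le L\bigl(n^{-1/4}+TP^{-2\theta}+T^{1/2}P^{-1/8}\bigr)\le L\bigl(\sqrt{a_n}+P^{-\theta}\bigr).
$$
Since $\omega$ is non-decreasing and bounded, $\omega(a)\le L(\sqrt a+P^{-\theta})$ for all $a\ge0$. Squaring gives (1.8) for $P$ large. Theorem 1.3 is proved. $\square$

**Proof of Corollary 1.4:** Let $C_P\to C$ along a subsequence. By Helly's theorem we may assume that $E_P$ converges pointwise to a non-decreasing function $E\le G_0$. Theorem 1.3 gives, for all $s\le t$,
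$$
C(t,s)\ge c,\qquad1-C(t,s)\le L\bigl(E(\infty)-E(s)\bigr).
$$
The second bound is (ii). Since $|C(t,s)-C(t',s)|\le\sqrt{2-2C(t,t')}$, it also shows that $C(t,s)$ converges as $t\to\infty$. This gives (i). The last assertion follows from (1.7) and Proposition 1.1 by a diagonal argument. $\square$

**Proof of Corollary 1.5:** Write $x_0=\sqrt N\zeta/|\zeta|$, where $\zeta$ is a standard Gaussian vector independent of the disorder. Fix an odd $k$ with $\gamma_k>0$. For $P\ge k$ and $q\in[-1,1]$,
$$
\gamma_k^2(1-q)/2\le\xi(1)-\xi(q)\le G_0^2(1-q).
$$
By the Sudakov–Fernique inequality, the upper bound gives $E_P^*\le G_0$. The lower bound shows that the increments of $-H_{N,P}(x)+h\,\zeta\cdot x$ are dominated by those of $(1+h^2/\gamma_k^2)H_{N,P}(x)$. We evaluate the first of these fields at $x_t$, and use Sudakov–Fernique together with Gaussian concentration. This yields
$$
E_P(t)+hC_P(t,0)\le E_P^*+h^2G_0/\gamma_k^2 .
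$$
By (1.7) it suffices to take $h=c\gamma_k^2/(2G_0)$. $\square$

## 5. The $3+p$ model

We now turn to prediction (2), for a polynomial mixture. The aging solution of Cugliandolo and Kurchan, with a single effective temperature, reaches the depth
$$
E_{\rm th}=\frac{\xi'(1)^2+\xi(1)\bigl(\xi''(1)-\xi'(1)\bigr)}{\xi'(1)\sqrt{\xi''(1)}},
$$
whatever the initial value $\beta<\beta_d$ (see [FFR]). For pure models this is the familiar $2\sqrt{(p-1)/p}$. In the $3+4$ model, the authors of [FFR] observed numerically that the flow goes deeper when $\beta$ is close to $\beta_d$. We prove this effect for
$$
\xi(q)=\tfrac13q^3+q^p,\qquad p\text{ large}.
$$

**Theorem 5.1:** [Below the threshold.] *Let $1<\beta<\sqrt e$. Then $\beta<\beta_d$ for all large $p$, and*
$$
\liminf_{p\to\infty}\Bigl(\lim_{t\to\infty}E(t)-E_{\rm th}\Bigr)\ge\frac{\beta-1}3>0 .
$$

The idea is that the term of degree $p$ reaches its own threshold after a negligible displacement. At that time the cubic term still has its initial energy, which is lower than the aging solution allows. We use the instability of states above the threshold, as in [Se], through the expansion of the response function studied in [GM].

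**Proof:** We have
$$
\xi'(q)(1-q)/q=q(1-q)+pq^{p-2}(1-q).
$$
The second term is $o(1)$ for $q\le1-p^{-1/2}$, and the first is $o(1)$ otherwise. So $\beta_d^{-2}\to\max\{1/4,1/e\}=1/e$. Also $E_{\rm th}\to1+\xi(1)=7/3$. It therefore suffices to show that $\liminf_pE(\infty)\ge2+\beta/3$.

Suppose that $E(\infty)\le2+\beta/3-2\delta$ along a sequence of values of $p$, for some $\delta>0$. In particular $0\le E\le3$. Fix $\tau>0$. For $t\le\tau/\sqrt p$, (1.6) gives $C(t,0)=1-o(1)$. Hence $E^{(3)}(t)\ge\beta/3-o(1)$ by (1.5). For such $t$ and large $p$,
$$
\mu(t)=3E^{(3)}(t)+p\bigl(E(t)-E^{(3)}(t)\bigr)\le(2-\delta)p .
\tag{5.1}
$$

The interval $[0,\tau/\sqrt p]$ contains $\lfloor\sqrt p\rfloor$ consecutive intervals of length $\tau/p$. On one of them, say $[t_0,t_1]$, the depth increases by at most $3/\lfloor\sqrt p\rfloor$. By (1.6), $1-C=o(1/p)$ on $[t_0,t_1]^2$. Thus, on this square, $C^{p-1}=1-o(1)$ and $\xi''(C)\ge\lambda^2$, with $\lambda=(1-o(1))p$.

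By (1.3), the function $\widetilde R(t,s)=R(t,s)\exp(\int_s^t\mu)$ satisfies, for $t_0\le s\le t\le t_1$,
$$
\partial_t\widetilde R(t,s)\ge\lambda^2\int_s^t\widetilde R(t,v)\widetilde R(v,s)dv,\qquad\widetilde R(s,s)=1 .
$$
Iterating from $\widetilde R\ge1$ produces the Catalan numbers $\mathrm{Cat}_k$:
$$
\widetilde R(t,s)\ge\sum_{k\ge0}\mathrm{Cat}_k\frac{(\lambda(t-s))^{2k}}{(2k)!}=\int_{-2}^2e^{\lambda(t-s)y}\varrho(dy),
\tag{5.2}
$$
where $\varrho$ is the semicircle law. On the other hand, (1.5) gives
$$
3\ge E^{(p)}(t_1)\ge(1-o(1))\,p\int_{t_0}^{t_1}R(t_1,s)ds .
$$
Inserting (5.1) and (5.2) and letting $p\to\infty$, we find
$$
\int_0^\tau\int_{-2}^2e^{(y-2+\delta)z}\varrho(dy)\,dz\le3 .
$$
Since $\varrho$ charges $(2-\delta,2]$, this is false for large $\tau$. $\square$

## A. Appendix

### A.1. A result of Dembo and Subag.

Fix a polynomial $\xi$, and $\beta\ge0$ such that
$$
\beta^2\xi(q)+q+\log(1-q)\le0\quad\text{on }[0,1).
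$$
Integrating (1.2) shows that this holds for $\beta<\beta_d$. For $b<\infty$, consider the diffusion in $\mathbb R^N$
$$
dy_t=-b^{-1}f_\ell'(|y_t|^2/N)\,y_t\,dt-\nabla H_{N,P}(y_t)\,dt+b^{-1/2}dW_t ,
$$
started from the spherical Gibbs measure at inverse temperature $\beta$. Here $f_\ell(r)=\ell(r-1)^2+f_0(r)$, where $f_0$ is a suitable confining potential.

The main theorem of [DS] in the replica symmetric case, together with the proposition on the limit $\ell\to\infty$ that follows it, gives the following after a linear change of time. As $N\to\infty$ and then $\ell\to\infty$, the functions $y_t\cdot y_s/N$ and $-H_{N,P}(y_t)/N$ converge in probability, uniformly on compact sets, to limits $C^b$ and $E^b$. There is a continuous $R^b$, with $R^b(t,t)=C^b(t,t)=1$, such that (1.3)–(1.5) hold with $\mu$ increased by $1/(2b)$. For $\beta=0$ this goes back to [BDG2, DGM].

### A.2. Proof of Proposition 1.1.

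By Itô's formula, the projection $z_t=\sqrt Ny_t/|y_t|$ satisfies
$$
dz_t=\frac{\sqrt N}{|y_t|}\,\Pi_t\bigl(-\nabla H_{N,P}(y_t)dt+b^{-1/2}dW_t\bigr)-\frac{N-1}{2b|y_t|^2}\,z_t\,dt ,
$$
where $\Pi_t$ is the projection orthogonal to $z_t$. With probability tending to one, on the ball of radius $2\sqrt N$, the gradient of $H_{N,P}$ is $O(\sqrt N)$ and has Lipschitz constant $O(1)$ [HS, Proposition 2.3]. Also $|y_t|^2/N\to C^b(t,t)=1$.

Let $x_t$ be the gradient flow started at $y_0$. The inequalities of Doob and Gronwall show that $\sup_{t\le T}|y_t-x_t|/\sqrt N\to0$ in probability, when $N$, $\ell$ and $b$ tend to infinity in this order. It follows that $(C^b,E^b)$ converges locally uniformly as $b\to\infty$, and that its limit $(C,E)$ is the limit of $(C_N,E_N)$.

Consider any continuous solution of the equations, with $b\le\infty$. As long as $C$ and $R$ are non-negative, (1.3) and (1.4) show that both are at least $\exp(-\int_s^t\mu)$. By continuity they are therefore positive at all times. In particular $\mu\ge0$.

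Iterating (1.3) then bounds $R^b$ from above by the series in (5.2), with $\lambda^2=\xi''(1)$. So $R^b$ and $\mu^b$ are locally bounded, uniformly in $b$. Gronwall's lemma applied to (1.3) now shows that $R^b$ converges locally uniformly along with $C^b$. We may thus pass to the limit in the integrated form of the equations.

The remaining properties hold at finite $N$ and are preserved in the limit. Indeed $C_N$ is a Gram kernel, $\dot E_N=|\dot x_t|^2/N$, and
$$
|x_t-x_s|^2\le(t-s)\int_s^t|\dot x_u|^2du=N(t-s)\bigl(E_N(t)-E_N(s)\bigr).\qquad\square
$$
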